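\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$~\textsc{Step #1.} \textit{#2}}

\begin{document}
\title{\textbf{Self-Similar Extinction of Generic Solutions\\ to the Fast Diffusion Equation with Small Exponent\\ on Bounded Domains}}
\author{Claude}
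\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Below the Sobolev exponent $m_s=\frac{N-2}{N+2}$, formal analysis suggests that solutions of the Cauchy--Dirichlet problem for $u_t=\Delta u^m$ concentrate and vanish with a self-similar profile of the second kind. We prove this for small exponents, in every smooth bounded domain of $\RR^N$, $N\ge3$, and for an open and dense set of initial data. No symmetry, convexity or closeness to the profile is assumed. The smallness required of $m$ depends on the domain and on the datum.

The solution concentrates at one interior point. It converges in relative error, uniformly up to the boundary and at an algebraic rate, to the anomalous self-similar solution corrected by the Green function. This yields a Global Harnack Principle with matching sides and the exact extinction rate of the $L^q$ norms. We also identify how the datum selects the extinction point and time: as $m\to0$ they converge to the maximum point and the maximum value of its Green potential.
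\end{abstract}

\noindent\textbf{Keywords.} Very fast diffusion, extinction profiles, anomalous exponents, Global Harnack Principle, obstacle problem.\\[1mm]
\textsc{Mathematics Subject Classification.} 35K67, 35B40, 35C06, 35R35.

{\footnotesize\tableofcontents}

\section{Introduction}
The Fast Diffusion Equation
\begin{equation}\label{FDE}\tag{FDE}
u_t=\Delta u^m,\qquad 0<m<1,
\end{equation}
describes a diffusion that becomes infinitely fast at low densities. We consider it in a smooth bounded domain $\Omega\subset\RR^N$, $N\ge3$:
\begin{equation}\label{CDP}\tag{CDP}
\left\{\begin{array}{ll}
u_t=\Delta u^m&\text{in }(0,\infty)\times\Omega,\\
u=0&\text{on }(0,\infty)\times\partial\Omega,\\
u(0,\cdot)=u_0\ge0&\text{in }\Omega.
\end{array}\right.
\end{equation}
Every bounded solution vanishes identically at a finite time $T$. The problem of describing $u$ as $t\to T$ goes back to Berryman--Holland \cite{BH}, and the answer depends on the position of $m$ with respect to $m_s=\frac{N-2}{N+2}$.

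\smallskip\noindent\textbf{Earlier work.} For $m>m_s$ the solution approaches a separable one, $(T-t)^{1/(1-m)}S(x)$, see \cite{BH,FS}. The convergence holds in relative error \cite{BGV}, and its rates are understood \cite{BF21,Ak,CMS}. For $m=m_s$ bubbles and logarithmic corrections appear, see Galaktionov--King \cite{GK}, Sire--Wei--Zheng \cite{SWZ} and Jin--Xiong \cite{JX}.

Much less is known in the subcritical range $m<m_s$. Bonforte--Figalli \cite[Section 8]{BF24} prove a Global Harnack Principle (GHP) which bounds $u^m/\dist(\cdot,\partial\Omega)$ between two different powers of $T-t$, the upper one with a negative exponent. They also discuss the rescaled norms in star-shaped domains \cite[Section 9.3]{BF24}, and leave the actual rate and profile open. Another question raised in \cite{BF24}, in the range $m>m_s$, is how the datum selects the asymptotic state.

The formal analysis of King \cite{K93}, \cite[Section 5]{K10} points to self-similar solutions of the second kind. By \cite{K93} and Peletier--Zhang \cite{PZ}, for each $0<m<\frac{N-2}{N}$ there is exactly one pair $(\alpha,b)$ for which \eqref{FDE} has a solution in $\RR^N$ of the form
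\begin{equation}\label{King}
K(s,x)=s^{\alpha}F(x/s^{b}),\qquad s=T-t,\qquad (1-m)\alpha+2b=1,
\end{equation}
with $F$ smooth, positive and radial, and $|y|^{N-2}F^m(y)$ tending to a positive limit at infinity. The profile is unique up to the scaling $F\mapsto\mu^{2/(1-m)}F(\mu\,\cdot)$. We call such an $F$ an \emph{anomalous profile}. Galaktionov--Peletier \cite{GP} proved that these solutions describe the extinction of radial, rapidly decaying solutions of the Cauchy problem. We are not aware of a published proof that they describe any solution of \eqref{CDP}.

\smallskip\noindent\textbf{Main results.} Let $G$ be the Green function of $\Omega$ and $\Gamma$ the fundamental solution of $-\Delta$.

\begin{defn}[Nondegenerate data]\label{Def.nondeg}
A function $0\le u_0\in L^\infty(\Omega)$ is \emph{nondegenerate} if its potential $U_0=\int_\Omega G(\cdot,z)u_0(z)\,dz$ attains its maximum at a single point $x_0$, $u_0$ is H\"older continuous near $x_0$, and $D^2U_0(x_0)$ is negative definite.
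\end{defn}

\begin{thm}[Extinction profile and selection of the extinction point]\label{Thm.main}
Let $u_0$ be nondegenerate. There is $m_0=m_0(\Omega,u_0)>0$ such that, for every $0<m<m_0$, the solution of \eqref{CDP} has the following behaviour. There are a point $x_*\in\Omega$, an anomalous profile $F$ and constants $C,\gamma>0$ such that, for $t$ close to $T$,
\begin{equation}\label{main.est}
\sup_{x\in\Omega}\left|\frac{u^m(t,x)}{\omega(x)\,K^m(T-t,x-x_*)}-1\right|\le C(T-t)^{\gamma},
\qquad \omega(x):=\frac{G(x,x_*)}{\Gamma(x-x_*)},
\end{equation}
where $\omega(x_*)=1$. The exponents satisfy $\alpha>0$ and $0<b<\frac12$. As $m\to0$,
\begin{equation}\label{selection}
x_*\to x_0,\qquad T\to U_0(x_0),\qquad \alpha\to0 .
\end{equation}
The same $m_0$ gives \eqref{main.est} for all nonnegative data that are close enough to $u_0$ in $L^\infty(\Omega)$ and in H\"older norm near $x_0$.
\end{thm}

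\begin{cor}[Sharp GHP and extinction rates]\label{Cor.GHP}
In the setting of Theorem \ref{Thm.main}, as $s=T-t\to0$,
\[
\frac{u^m(t,x)}{\dist(x,\partial\Omega)}\asymp s^{m\alpha}\Big(1+\frac{|x-x_*|}{s^b}\Big)^{2-N}\qquad\text{uniformly in }\Omega .
\]
Moreover, $s^{-\alpha-Nb/q}\|u(t)\|_{L^q(\Omega)}\to\|F\|_{L^q(\RR^N)}$ for $1\le q\le\infty$, and
\[
s^{-m\alpha-(N-2)b}\,u^m(t,\cdot)\to(\alpha+Nb)\|F\|_{L^1(\RR^N)}\,G(\cdot,x_*)\quad\text{locally uniformly in }\overline\Omega\setminus\{x_*\}.
\]
\end{cor}

\begin{prop}[Genericity]\label{Prop.generic}
For $0<\beta<1$, the nondegenerate data form an open and dense subset of $\{u_0\in C^\beta(\overline\Omega):u_0\ge0\}$. If $\Omega$ is convex, positive constants are nondegenerate.
\end{prop}

\begin{rem}[Scope of the results]\label{Rem.scope}~
\begin{enumerate}[label=(\roman*),leftmargin=20pt]\itemsep1pt
\item \textit{What is not proved.} We do not reach the whole range $0<m<m_s$. For fixed $m$ we obtain an open set of data. It contains any given compact set of nondegenerate data once $m$ is small, but we do not show that it is dense for that $m$.
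\item \textit{Nondegeneracy cannot be dropped.} A radial solution in an annulus stays radial, so it cannot concentrate at one point. On the other hand, the theorem does apply in annuli, although these carry separable solutions for every $m$.
\item \textit{The critical norm.} Let $p_c=N(1-m)/2$. By Corollary \ref{Cor.GHP}, $s^{-1/(1-m)}\|u(t)\|_{L^q}$ tends to zero for $q<p_c$, to infinity for $q>p_c$, and to a finite positive limit for $q=p_c$. So the blow-up statement in \cite[Section 9.3]{BF24} cannot include the endpoint $q=p_c$.
\end{enumerate}
\end{rem}

\noindent\textbf{Ideas of the proof.} The potential $U=(-\Delta)^{-1}u$ solves the dual equation $U_t=-(-\Delta U)^m$, on which the Green function method of \cite{BF24} also rests. For $m=0$ the equation becomes the sign diffusion (cf. \cite{BF12}), and $U(t)$ solves the obstacle problem with obstacle $U_0-t$. This is the problem of a contracting Hele-Shaw bubble. Such a bubble generically disappears at an extremum of a Newtonian potential and has the shape of an ellipsoid, see Entov--Etingof \cite{EE} and McCue--King--Riley \cite{MKR}.

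The difficulty is that \emph{every} ellipsoid gives a self-similar solution of the limit problem, whereas \eqref{main.est} asserts a radial profile. So the limits $m\to0$ and $t\to T$ do not commute, and the rounding cannot be seen on any fixed range of scales. We proceed as follows.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]\itemsep1pt
\item Near the potential of an ellipsoid, the difference of two solutions contracts under renormalization, except for its second order Taylor polynomial at the centre.
\item The solutions of the Cauchy problem that start from the characteristic function of an ellipsoid have exactly as many parameters as there are quadratic polynomials. A degree argument selects one of them which is asymptotic to $u$. This argument is of the kind used for blow-up problems in \cite{BK,MZ}.
\item These special solutions have $N$ planes of symmetry. For them an exact maximum principle shows that the eccentricity decreases, however weak the effect is.
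\end{enumerate}
The result of \cite{PZ} is used only to identify the profile and exponents that we construct.

\smallskip\noindent\textbf{Plan of the paper.} Section \ref{Sec.dual} collects the facts we need on the dual equation and on ellipsoids. Section \ref{Sec.core} proves the estimates in (a), uniformly as $m\to0$. Section \ref{Sec.ell} carries out (c). Section \ref{Sec.asympt} contains (b) and the proofs of the main results.

\section{The dual equation and the potentials of ellipsoids}\label{Sec.dual}
From now on $0<m\le\frac1{8N}$. By a \emph{solution in $D$} we mean one of the following, possibly translated in time: the solution of \eqref{CDP} in a smooth bounded domain $D$ with a bounded datum, or the solution in $D=\RR^N$ with a bounded, compactly supported datum. Data are nonnegative.

The following facts are standard, see \cite{HP,DK,Va,BF24}. Solutions are unique, they obey the comparison principle, and they depend continuously on the datum in $L^1$. They are continuous after the initial time, and smooth and positive in $D$ until they vanish identically. If $u$ is a solution, so is
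\begin{equation}\label{scaling}
A^{-1}u(A^{1-m}\ell^2t,\ell x),\qquad A,\ell>0 .
\end{equation}
In $\RR^N$, comparison with a harmonic function gives $u^m\le C(1+|x|)^{2-N}$.

Capital letters denote potentials: $U(t)=(-\Delta)^{-1}u(t)$ with the Green function of $D$. Both $u$ and $U$ are extended by zero outside $D$. The function $U$ is continuous up to the initial time, and
\[
U_t=-u^m=-(-\Delta U)^m\quad\text{in }D.
\]
If $D=\RR^N$, then $\nabla U$ is also continuous up to the initial time, and $U+|x||\nabla U|\to0$ at infinity, uniformly in $t$.

\smallskip\noindent\textbf{Time monotonicity.} If $u$ is defined for $t\ge t_0$, the B\'enilan--Crandall estimate \cite{BC} states that $(t-t_0)^{-m/(1-m)}u^m(t,x)$ is nonincreasing in $t$. Integrating, we get
\begin{equation}\label{BC}
\Big(1+\frac h{t-t_0}\Big)^{-\frac m{1-m}}\frac{U(t)-U(t+h)}h\le u^m(t)\le\Big(1-\frac h{t-t_0}\Big)^{-\frac m{1-m}}\frac{U(t-h)-U(t)}h .
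\end{equation}
The left inequality holds for $h>0$, the right one for $0<h<t-t_0$.

\begin{lem}[Comparison of potentials]\label{Lem.comp}
Let $O\subset D$ be open, let $\varrho\ge0$ be continuous in $O$, and let $\Psi$ be continuous in $[t_0,t_1]\times\overline O$ and $C^1$ in $t$. The inequalities for $\Delta\Psi$ below are meant in the sense of distributions.
\begin{enumerate}[label=\rm(\roman*),leftmargin=24pt]\itemsep0pt
\item Let $-\Delta\Psi\ge\varrho$ and $\Psi_t\ge-\varrho^m$, with $\Psi\ge0$ if $O$ is unbounded. If $U\le\Psi$ on the parabolic boundary, then $U\le\Psi$.
\item Let $O$ be bounded, $-\Delta\Psi\le\varrho$ and $\Psi_t\le-\varrho^m$. If $U\ge\Psi$ on the parabolic boundary, then $U\ge\Psi$.
\end{enumerate}
\end{lem}
\begin{proof}
At a positive maximum of $U-\Psi-\eta(t-t_0)$, $\eta>0$, we have $u\ge\varrho$, since otherwise $U-\Psi$ would be strictly subharmonic near that point. Then $U_t\le-\varrho^m\le\Psi_t$, a contradiction. Part (ii) is symmetric.
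\end{proof}

\noindent\textbf{Differences of solutions.} Where two solutions are positive, $f=U_1-U_2$ satisfies
\begin{equation}\label{lin}
f_t=a\Delta f,\qquad a=m\int_0^1\big(zu_1+(1-z)u_2\big)^{m-1}dz\ \ge\ m\max\{u_1,u_2\}^{m-1}.
\end{equation}
The touching argument above gives the weak maximum principle for \eqref{lin}, with no bound on $a$, as soon as the desired inequality holds in the limit $|x|\to\infty$. We use the weight
\[
\chi(x)=(1+|x|^2)^{-1/4},\qquad\text{which satisfies}\qquad-\Delta\chi\ge\tfrac14\chi^5 .
\]
If $u_1$ is a solution in $D$ and $u_2$ one in $\RR^N$, then $|f|=U_2$ decreases in time outside $D$. Hence, as long as neither solution has vanished,
\begin{equation}\label{wmax}
t\mapsto\sup_{\RR^N}|f(t)|/\chi\quad\text{is nonincreasing.}
\end{equation}

\noindent\textbf{Ellipsoids.} For a positive definite matrix $H$ of trace one, put $Q_H(x)=1-\frac12x\cdot Hx$. There is a centred solid ellipsoid $E_H$, with the same axes as $H$, whose Newtonian potential $Z_H=\Gamma*\mathbf 1_{E_H}$ equals $Q_H$ on $E_H$; see \cite[(5.4)]{DF} or \cite{EW}. For $t<1$ let $Z_H(t,x)=(1-t)Z_H(x/\sqrt{1-t})$. In the frame of the axes, with semiaxes $\xi_i$, the classical formula for the potential reads
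\begin{equation}\label{Zformula}
Z_H(t,x)=\frac{\xi_1\cdots\xi_N}4\int_0^\infty\Big(1-t-\sum_i\frac{x_i^2}{\xi_i^2+z}\Big)_+\frac{dz}{\prod_i\sqrt{\xi_i^2+z}} .
\end{equation}
Thus $Z_H(t)$ is superharmonic, decreases along rays, and satisfies $Z_H(t)\ge Q_H-t$. It equals $Q_H-t$ on $\sqrt{1-t}\,E_H$ and is harmonic outside. In particular $Z_H$ is the least nonnegative superharmonic majorant of $Q_H$, so $E_H$ is unique.

Let $\HH_\lambda=\{H\ge\lambda I,\ \operatorname{tr}H=1\}$, where $0<\lambda\le1/N$. For $H\in\HH_\lambda$, the inclusion $E_H\subset\{Q_H>0\}$ bounds the semiaxes from above, and then $Z_H(0)=1$ bounds them from below. By uniqueness, $E_H$ depends continuously on $H$. For $H\in\HH_\lambda$, $-2\le t\le\frac34$ and $0<\rho\le1$, formula \eqref{Zformula} shows that $-\partial_tZ_H$ is nonincreasing in $t$, and that
\begin{equation}\label{Zbounds}
\begin{gathered}
Z_H+|x||\nabla Z_H|+|\partial_tZ_H|\le C(1+|x|)^{2-N},\\
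-\partial_tZ_H\le1-c\rho\quad\text{outside }(1+\rho)\sqrt{1-t}\,E_H .
\end{gathered}
\end{equation}

\section{Frozen core VS fast exterior}\label{Sec.core}
For small $m$ the diffusivity $mu^{m-1}$ is small where $u$ is of order one, and very large where $u^m$ is a definite amount below one. This section turns these two facts into estimates.

We fix $\lambda$, and an exponent $0<\beta<\frac12$ smaller than the De Giorgi--Nash exponent for ellipticity ratio $4$ in dimension $N$. In this section $C,c$ depend only on $N,\lambda,\beta$. The symbol $o(1)$ denotes a quantity that tends to zero as $m\to0$, uniformly with respect to the solutions and to $H\in\HH_\lambda$, when the parameters $\rho,\delta$ below are fixed and $L$ is bounded.

Choose $r_0,R>0$ such that $B_{8r_0}\subset E_H$, and $Q_H\le-2$ outside $B_{R/2}$, for all $H\in\HH_\lambda$. In particular $\sqrt2E_H\subset B_{R/2}$. Set
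\[
\|f\|=\sup_{\RR^N}\frac{|f|}\chi+\|f\|_{C^{2,\beta}(B_{r_0})},\qquad
\|f\|_*=\sup_{\RR^N}\frac{|f|}\chi+\|f\|_{C^{2,\beta}(B_{2r_0})}.
\]
If $k,\mu$ are close to $1$, then $\|kf(\mu\,\cdot)\|\le2\|f\|_*$. We write $Jf$ for the second order Taylor polynomial of $f$ at the origin. For a quadratic polynomial $p$ we put $|p|^2=p(0)^2+|\nabla p(0)|^2+|D^2p|^2$.

\begin{defn}[Prepared solutions]
Let $L\ge2$, $\delta>0$ and $H\in\HH_\lambda$. A solution in $D$, defined for $t\ge-L$, is \emph{$(\delta,L)$-prepared at $H$} if $D\supset B_R\cup B_{\delta^{-2}}$ and
\[
\|U(-L)-L-Q_H\|_{C^{2,\beta}(B_R)}\le\delta,\qquad U(-L)\le L-1\ \text{ outside }B_R,\qquad U(-L)\le L^2\chi .
\]
\end{defn}

\subsection{Estimates for one solution}
\begin{lem}[Approximation by an ellipsoid]\label{Lem.one}
There is $c_0>0$ with the following property. Let $0<\rho\le\frac18$ and $\delta\le c_0\rho^2$, let $u$ be $(\delta,L)$-prepared at $H$, and write $E=E_H$. Then, for $m$ small:
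\begin{enumerate}[label=\rm(\alph*),leftmargin=24pt]\itemsep0pt
\item $|U-Z_H|\le(C\delta+o(1))\chi$ in $[-1,\frac12]\times\RR^N$;
\item $\frac12\le u\le2$ in $[-L,0]\times(1-\rho)E$;
\item $u^m\le C\chi$ for $t\in[-\frac12,0]$, and $u^m\le1-c\rho$ for $t\in[-\frac\rho2,0]$, $x\notin(1+2\rho)E$;
\item $\|U(0)-Z_H(0,\cdot)\|_*\le C\delta+o(1)$, and $JU(0)=JU(-L)-L+o(1)$.
\end{enumerate}
\end{lem}
\begin{proof} We drop the subscript $H$.

\step{1}{Upper bound.} Let $t_1\in[-1,\frac12]$ and $\psi=\min\{1,(R_1/|x|)^{1/2}\}$, with $R_1=\max\{R,L^4\}$. The function $\psi$ is superharmonic. The three conditions on $U(-L)$, used respectively in $B_R$, in $B_{R_1}\setminus B_R$ and outside $B_{R_1}$, give $U(-L)\le Z(t_1-\delta)+(L+t_1)\psi$. For $0<\eta<1$ consider
\[
\Psi=Z(t_1-\delta)+\big[(1-\eta)(t_1-t)+\eta(L+1)\big]\psi+\eta\chi,\qquad-L\le t\le t_1 .
\]
Then $\Psi(-L)\ge U(-L)$ and $-\Delta\Psi\ge\eta\chi^5/4$. For $m$ small we also have $\Psi_t=-(1-\eta)\psi\ge-(\eta\chi^5/4)^m$ everywhere. By Lemma \ref{Lem.comp}, $U\le\Psi$. As $\eta$ is arbitrary,
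\begin{equation}\label{up}
U(t)\le Z(t_1-\delta)+(t_1-t)\psi+o(1)\chi,\qquad-L\le t\le t_1 .
\end{equation}
The choice $t=t_1$ and \eqref{Zbounds} give the upper bound in (a).

\step{2}{Lower bound.} Let $0\le\zeta\le1$ be a cutoff supported in $B_R$ and equal to $1$ on $B_{R/2}$. The function $\Psi_0=\zeta\,(L+Q-\delta)$ satisfies $\Psi_0\le U(-L)$ and $-\Delta\Psi_0\le CL$. By Lemma \ref{Lem.comp}, $U\ge\Psi_0-(CL)^m(t+L)$ in $B_R$. Hence
\begin{equation}\label{low}
U\ge Q-t-\delta'\quad\text{in }[-L,\tfrac12]\times B_{R/2},\qquad\delta'=\delta+o(1).
\end{equation}
Let $t\in[-1,\frac12]$. Then $U(t)\ge Z(t+\delta')$ on the ellipsoid outside which $Z(t+\delta')$ is harmonic. Since $U(t)$ is nonnegative, and superharmonic in $D\supset B_{\delta^{-2}}$, we get
\[
Z(t+\delta')-U(t)\le C\max\{\delta^{-2},|x|\}^{2-N}\le C\delta\chi .
\]
This proves (a).

\step{3}{The density does not move in the core.} Let $g=U-U(-L)+t+L$. By \eqref{up} with $t_1=\rho/2$ and by \eqref{low},
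\[
|g|\le2\delta+o(1)\quad\text{in }[-L,\tfrac\rho2]\times(1-\tfrac\rho2)E .
\]
Suppose that $|g|\le\eta$ in $[-L,\frac\rho2]\times\overline B_r(x)$, with $B_r(x)\subset E$. Put $\bar u=u(-L,x)=1+O(\delta)$, $\eta'=\eta+CmL$ and $\nu=C\delta r^\beta+2N\eta'/r^2$. If $\nu\le\frac14$, Lemma \ref{Lem.comp} applies in $B_r(x)$ to the barriers
\[
\Psi_\pm(t,y)=U(-L,y)\pm\eta'\frac{|y-x|^2}{r^2}-(\bar u\mp\nu)^m(t+L).
\]
At $y=x$ it gives
\begin{equation}\label{frozen}
|U(t,x)-U(-L,x)+\bar u^m(t+L)|\le Cm\nu\,(t+L),\qquad-L\le t\le\tfrac\rho2 .
\end{equation}
We use this twice. First take $r=2\rho r_0$ and $\eta=2\delta+o(1)$, so that $\nu\le\frac14$ if $c_0$ is small. We obtain $|g|\le CmL$ for $x\in(1-\frac34\rho)E$. Next take $r=m^{1/4}$ and $\eta=CmL$. We obtain \eqref{frozen} for $x\in(1-\rho)E$ with $\nu=o(1)$.

Now apply \eqref{BC} with $t_0=-L$ and $h=\sqrt\nu\,(t+L)$. For $-L<t\le0$ it yields $u^m(t,x)=\bar u^m+O(m\sqrt\nu)$. Thus $u(t,x)=\bar u+o(1)$, and (b) follows.

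\step{4}{The exterior.} The right inequality in \eqref{BC} with $h=\frac12$, together with (a), gives the first bound in (c). With $h=\rho/2$ and $t\in[-\frac\rho2,0]$ it gives
\[
u^m(t,x)\le(1+o(1))\Big(-\partial_tZ(-\rho,x)+\frac{C\delta+o(1)}\rho\Big).
\]
Since $(1+\rho)^{3/2}\le1+2\rho$, the second bound follows from \eqref{Zbounds} if $c_0$ is small.

\step{5}{Schauder estimates.} Use the time $t'=m(t+L)\in[0,mL]\subset[0,1]$. In $B_{6r_0}$ we have $u_{t'}=\operatorname{div}(u^{m-1}\nabla u)$, with $\frac12\le u\le2$ and with initial values bounded in $C^\beta$. The De Giorgi--Nash estimate up to the initial time bounds $u$ in $C^{\beta,\beta/2}$ on $B_{5r_0}$.

For two such solutions, \eqref{lin} reads $f_{t'}=(a/m)\Delta f$, and $a/m$ is bounded, bounded away from zero and H\"older continuous, uniformly in $m$. The local Schauder estimate up to the initial time (see \cite[Chapters III and IV]{LSU} for both estimates) bounds $f$ in $C^{2+\beta,1+\beta/2}$ on $B_{2r_0}$. In particular
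\begin{equation}\label{Schauder}
\|f(0)\|_{C^{2,\beta}(B_{2r_0})}+\frac{|Jf(0)-Jf(-L)|}{(mL)^{\beta/2}}\le C\Big(\|f(-L)\|_{C^{2,\beta}(B_R)}+\sup_{[-L,0]\times B_{5r_0}}|f|\Big).
\end{equation}
This also applies when the second potential is $Q-t$, which solves the dual equation with density $1$. For $f=U-(Q-t)$ the right-hand side is at most $C\delta+o(1)$, by \eqref{up} and \eqref{low}. Together with (a), this proves (d).
\end{proof}

\subsection{Estimates for two solutions}
\begin{lem}[The core controls the difference]\label{Lem.two}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $u_1$ be a solution in $D$ and $u_2$ a solution in $\RR^N$, both $(\delta,L)$-prepared at $H$. Let $f=U_1-U_2$ and
\[
n_1=\|f(-L)\|_{C^{2,\beta}(B_R)},\qquad n_2=\sup_{\RR^N}\frac{|f(-L)|}\chi,\qquad n_3=\sup_{\RR^N\setminus D}\frac{U_2(-1/2)}\chi,
\]
with $n_3=0$ if $D=\RR^N$. Then, for $m$ small,
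\[
\|f(0)\|_*\le C(n_1+n_3)+\eta\,n_2,\qquad|Jf(0)-Jf(-L)|\le o(1)(n_1+n_2).
\]
\end{lem}
\begin{proof}
Let $\rho\le\frac18$, to be chosen, and $\delta=c_0\rho^2$. By Lemma \ref{Lem.one}(a) neither solution vanishes before $t=\frac12$. By \eqref{wmax}, $|f|\le n_2\chi\le n_2$ up to that time.

\step{1}{The core.} In $[-L,0]\times(1-\rho)E$ we have $a\le Cm$, by Lemma \ref{Lem.one}(b). For $x\in(1-2\rho)E$ and $r=8\rho r_0$, compare $\pm f$ in $B_r(x)$ with the supersolution $n_1+n_2r^{-2}\big(|y-x|^2+Cm(t+L)\big)$. At $y=x$ this gives
\begin{equation}\label{coreest}
|f|\le n_1':=n_1+o(1)n_2\qquad\text{in }[-L,0]\times(1-2\rho)E .
\end{equation}

\step{2}{The transition layer.} We have no useful bound on $a$ here, so we use a harmonic barrier. Every point of $(1+2\rho)E\setminus(1-2\rho)E$ lies within distance $C\rho$ of a ball $B_r(z)\subset(1-2\rho)E$ whose radius $r\le R/4$ depends only on $N,\lambda$. The function
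\[
n_1'+2n_2\big(1-(r/|y-z|)^{N-2}\big)
\]
is harmonic in $y$ outside $B_r(z)$. It is at least $n_1'$ there, and at least $n_2$ outside $B_R$. So it dominates $|f|$ on the parabolic boundary of $[-L,0]\times(D\setminus B_r(z))$, hence everywhere in this set. Thus
\[
|f|\le n_1'+C\rho\,n_2\qquad\text{in }[-L,0]\times(1+2\rho)E .
\]

\step{3}{The exterior.} By Lemma \ref{Lem.one}(c) and \eqref{lin}, in $[-\frac\rho2,0]\times(D\setminus(1+2\rho)E)$ we have
\[
a\ge m\,(C\chi)^{-4}(1-c\rho)^{5-1/m}=:\Theta\chi^{-4},\qquad\text{where }\Theta\to\infty\text{ as }m\to0 .
\]
Since $-\Delta\chi\ge\chi^5/4$, the function
\[
\big[C(n_1'+\rho\,n_2)+n_3+n_2e^{-\Theta(t+\rho/2)/4}\big]\chi
\]
is a supersolution in this set. It dominates $|f|$ on the parabolic boundary and outside $D$. Hence $|f(0)|\le\big[C(n_1+n_3)+(C\rho+o(1))n_2\big]\chi$ in $\RR^N$.

We conclude by \eqref{Schauder} and \eqref{coreest}, taking $\rho$ to be a small multiple of $\min\{\eta,1\}$.
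\end{proof}

\subsection{One renormalization step}
For $0<\vartheta<1$, a function $f(t,x)$ and a polynomial $p$, set
\[
S_\vartheta f(y)=\vartheta^{-1}f(1-\vartheta,\sqrt\vartheta\,y),\qquad\Lambda_\vartheta p(y)=\vartheta^{-1}p(\sqrt\vartheta\,y).
\]
Note that $|p|\le|\Lambda_\vartheta p|\le\vartheta^{-1}|p|$. From now on $Z_H$ stands for $Z_H(0,\cdot)$.

\begin{prop}[Contraction modulo quadratic polynomials]\label{Prop.step}
There are $\theta\in(0,\frac1{32}]$ and $\eps,d_0,C_1>0$, depending only on $N,\lambda,\beta$, such that the following holds for $m$ small, $\vartheta\in[\theta^3,\theta]$ and $H\in\HH_\lambda$. Let $w$ be a solution in $\RR^N$ with $\|W(0)-Z_H\|\le2\eps$.
\begin{enumerate}[label=\rm(\roman*),leftmargin=24pt]\itemsep1pt
\item If $JW(0)=Q_H$, then
\[
\|S_\vartheta W-Z_H\|_*\le\frac\eps{50},\qquad JS_\vartheta W=Q_H+o(1),\qquad w^m(1-\vartheta,\sqrt\vartheta\,y)\le C\chi(y).
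\]
\item Let $u$ be a solution in $D\supset B_d$, $d_0\le d\le\infty$, with $\|U(0)-Z_H\|\le2\eps$. Then $u$ does not vanish up to time $1-\vartheta$, and $f=U-W$ satisfies
\[
\|S_\vartheta f\|_*\le C_1|\Lambda_\vartheta Jf(0)|+\frac{\|f(0)\|}{100}+C_1d^{-1/2},\qquad|JS_\vartheta f-\Lambda_\vartheta Jf(0)|\le o(1)\|f(0)\| .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\tilde U(t,y)=\vartheta^{-1}U(1-\vartheta+\vartheta t,\sqrt\vartheta\,y)$, and define $\tilde W,\tilde f$ likewise. By \eqref{scaling}, $\tilde U$ and $\tilde W$ are potentials of solutions defined for $t\ge-L$, where $L=\vartheta^{-1}-1$. If $R\sqrt\theta\le r_0$, then for every function $g$
\begin{equation}\label{Taylor}
\begin{gathered}
\|\vartheta^{-1}g(\sqrt\vartheta\,\cdot)\|_{C^{2,\beta}(B_R)}\le C\big(|\Lambda_\vartheta Jg|+\vartheta^{\beta/2}\|g\|\big),\\
|\vartheta^{-1}g(\sqrt\vartheta\,y)|\le\vartheta^{-5/4}\|g\|\chi(y).
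\end{gathered}
\end{equation}
Moreover $\vartheta^{-1}Z_H(\sqrt\vartheta\,y)=L+Q_H(y)$ in $B_R$. This function decreases along rays, so it is at most $L-2$ outside $B_R$. Hence, if $\theta$ is small and $2\eps\le\theta^3$, both rescaled solutions are $(\delta,L)$-prepared at $H$ whenever $\delta\ge C\eps\theta^{-3}$ and $d\ge\max\{R,\delta^{-2}\}$.

In case (i), $\tilde W$ is prepared with the smaller value $\delta=C\theta^{\beta/2}\eps$. So (i) follows from Lemma \ref{Lem.one}(c),(d) with $\rho=\frac18$, if $\theta$ is small.

For (ii) we use Lemma \ref{Lem.two} with $\eta=\theta^4$. By \eqref{Taylor},
\[
Cn_1+\eta\,n_2\le C|\Lambda_\vartheta Jf(0)|+(C\theta^{\beta/2}+\theta^{1/4})\|f(0)\| .
\]
We fix $\theta$ so that the last coefficient is at most $\frac1{100}$, then $\delta$ as in Lemma \ref{Lem.two}, and finally $\eps$ and $d_0$.

It remains to bound $n_3$. At $t=-\frac12$, Lemma \ref{Lem.one}(a),(c) gives $\tilde W\le C\chi$, and $-\Delta\tilde W\le(C\chi)^{1/m}\le|y|^{-N-1}$ outside a fixed ball. Comparison with $C|y|^{2-N}-|y|^{1-N}$ gives $\tilde W\le C|y|^{2-N}$. Hence $n_3\le Cd^{-1/2}$.
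\end{proof}

\section{Ellipsoids VS balls}\label{Sec.ell}
In this section $w$ is the solution in $\RR^N$ with $w(0)=\mathbf 1_{E_H}$, and $T$ is its extinction time. We call $w$, and its images under translations and \eqref{scaling}, \emph{ellipsoidal solutions}. We use the axes of $E_H$ as coordinates, and fix $\kappa_0\ge\max_{i,j}\xi_i^2/\xi_j^2$. We apply Section \ref{Sec.core} with $\lambda=1/(N\kappa_0)$. Every smallness condition on $m$ below depends only on $N,\kappa_0,\beta$.

\subsection{Monotonicity of the eccentricity}
The solution $w$ is even in each variable. By the Aleksandrov reflection principle it is nonincreasing in each $|x_i|$, and so is $W$. For $0<t<T$ and $i\ne j$, the functions
\[
g_i=-\frac{\partial_iW}{x_i}\ge0,\qquad h_{ij}=\frac{\partial_{ij}W}{x_ix_j}
\]
are therefore smooth. Let $\kappa(t)\ge1$ be the least constant such that $g_i(t)\le\kappa(t)g_j(t)$ in $\RR^N$ for all $i,j$.

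Let $a=mw^{m-1}$ and $\PP=\partial_t-a\Delta$. Differentiating the dual equation, we find $\PP\,\partial_jW=0$ and, for $i\neq j$,
\begin{equation}\label{ids}
\PP(x_ix_jg_j)=2a\,x_ix_jh_{ij},\qquad\PP\,\partial_{ij}W=m(1-m)w^{m-2}\partial_iw\,\partial_jw .
\end{equation}
We write $\Sigma=\{x_i>0,\ x_j>0\}$.

\begin{lem}[The eccentricity does not increase]\label{Lem.ecc}
We have $h_{ij}\ge0$. The function $\kappa(t)$ is nonincreasing, and $\kappa(t)\le\kappa_0$.
\end{lem}
\begin{proof}
Fix $z>0$. Let $W_{\pm\pm}$ and $w_{\pm\pm}$ be the values at $x\pm ze_i\pm ze_j$, and put
\[
f=W_{++}+W_{--}-W_{+-}-W_{-+}.
\]
This function vanishes on $\partial\Sigma$ and at infinity. At $t=0$ it is nonnegative in $\Sigma$, because the integrand in \eqref{Zformula} is a convex function of a positive combination of $x_i^2$ and $x_j^2$.

Suppose that $f+\eta t$, $\eta>0$, has a negative minimum in $[0,t']\times\Sigma$, with $t'<T$. There $\Delta f\ge0$, that is, $w_{++}+w_{--}\le w_{+-}+w_{-+}$. By monotonicity, $w_{+-}$ and $w_{-+}$ lie between $w_{++}$ and $w_{--}$. Since the $m$-th power is concave and increasing,
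\[
w_{++}^m+w_{--}^m\le w_{+-}^m+w_{-+}^m .
\]
This means $f_t\ge0$, a contradiction. So $f\ge0$, and letting $z\to0$ gives $h_{ij}\ge0$.

For a constant $\kappa\ge1$, the function $x_ix_j(\kappa g_j-g_i)=x_j\partial_iW-\kappa x_i\partial_jW$ vanishes on $\partial\Sigma$ and at infinity. By \eqref{ids} it is a supersolution of $\PP$ in $\Sigma$, so its nonnegativity is preserved. Finally, $\kappa(0)\le\kappa_0$ follows by differentiating \eqref{Zformula}.
\end{proof}

\subsection{Normalized solutions}
For $0\le t<T$ define the height, length and time scales
\[
A(t)=w(t,0),\qquad\ell(t)^2=\frac{W(t,0)}{A(t)},\qquad\tau(t)=A(t)^{1-m}\ell(t)^2 .
\]
For any function $f$ put
\[
f^{[t]}(\sigma,y)=\frac{f(t+\tau(t)\sigma,\ell(t)y)}{A(t)\ell(t)^2}.
\]
Then $W^{[t]}$ is the potential of a solution, which we denote by $w^{[t]}$. It satisfies $w^{[t]}\le1$ for $\sigma\ge0$. We call $\NN_t=W^{[t]}(0,\cdot)$ the \emph{snapshot} at time $t$.

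We have $J\NN_t=Q_{H(t)}$, where $H(t)$ is diagonal with entries $g_i(t,0)/A(t)$. By Lemma \ref{Lem.ecc},
\begin{equation}\label{Hpinch}
H(t)\in\HH_\lambda,\qquad|H(t)-I/N|\le C(\kappa(t)-1).
\end{equation}
Finally, let $t^+=t+(1-\theta)\tau(t)$, $t_0=0$ and $t_{k+1}=t_k^+$. Thus $t_1=1-\theta$.

\begin{lem}[The snapshots stay close to ellipsoids]\label{Lem.snap}
Let $m$ be small. For $t=0$ and for all $t\in[t_1,T)$:
\begin{enumerate}[label=\rm(\roman*),leftmargin=26pt]\itemsep0pt
\item $\|\NN_t-Z_{H(t)}\|\le\eps/2$ and $w^{[t]}(0,\cdot)^m\le C\chi$;
\item $A(t^+)=(1+o(1))A(t)$, \ $\ell(t^+)^2=(1+o(1))\theta\,\ell(t)^2$, \ and \ $T-t=(1+o(1))\tau(t)$;
\item $\|\NN_t(\mu\,\cdot)-\NN_t\|\le C|\mu-1|$ for $|\mu-1|\le c$.
\end{enumerate}
Here $C,c$ do not depend on $m$ or $t$.
\end{lem}
\begin{proof}
Suppose that (i) holds at time $t$, as it does for $t=0$. Let $\vartheta\in[\theta^3,\theta]$ and $t'=t+(1-\vartheta)\tau(t)$. By Proposition \ref{Prop.step}(i), $t'<T$ and $JS_\vartheta W^{[t]}=Q_{H(t)}+o(1)$. Hence
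\begin{equation}\label{renorm}
\NN_{t'}=k\,(S_\vartheta W^{[t]})(\mu\,\cdot),\qquad k=1+o(1),\quad\mu=1+o(1),\quad H(t')=H(t)+o(1).
\end{equation}
Here $k$ and $\mu$ are smooth functions of the value and the Laplacian of $S_\vartheta W^{[t]}$ at the origin. We get $\|\NN_{t'}-Z_{H(t')}\|\le\eps/25+o(1)$. So (i) holds at $t'$, and the first two relations in (ii) hold at $t$.

Starting from $t=0$ we obtain (i) on $[1-\theta,1-\theta^3]$, which contains $[t_1,t_2]$. The map $t\mapsto t^+$ is continuous, so the image of $[t_{k-1},t_k]$ contains $[t_k,t_{k+1}]$. By induction, (i) holds on all these intervals. Since $\max W(t_k)=W(t_k,0)\to0$, we have $t_k\to T$. Summing the nearly geometric sequence $(1-\theta)\tau$ along the iterates of $t$ completes the proof of (ii).

For (iii), let $f=\mu^{2m/(1-m)}W(t,\mu x)-W(t,x)$. By \eqref{scaling} this is a difference of potentials of two solutions. Clearly $|Jf^{[t]}(0)|\le C|\mu-1|$ for all $t$, and $\|f^{[0]}(0)\|\le C|\mu-1|$ by \eqref{Zbounds}. As long as $\|f^{[t]}(0)\|\le\eps$, Proposition \ref{Prop.step}(ii) and \eqref{renorm} give
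\[
\|f^{[t']}(0)\|\le C\theta^{-3}|\mu-1|+\tfrac1{50}\|f^{[t]}(0)\| .
\]
The same induction gives $\|f^{[t]}(0)\|\le C|\mu-1|\le\eps$ for $\mu$ close to $1$. This implies (iii).
\end{proof}

\subsection{Rounding}
For the rest of this section $m$ is fixed and small. Constants may now depend on $m$, unless we say otherwise, and $\gamma>0$ may decrease from line to line.

For $t\ge t_1$ and $0\le\sigma\le\frac34$ we claim that
\begin{equation}\label{twosided}
c\,(1+|y|)^{2-N}\le w^{[t]}(\sigma,y)^m\le C\chi(y).
\end{equation}
The upper bound follows from Lemma \ref{Lem.snap}(i) and the B\'enilan--Crandall estimate with initial time $0$. Next, $W^{[t]}(\sigma,0)\ge1-\sigma\ge\frac14$. With the upper bound, this forces $w^{[t]}$ to have a definite mass in a fixed ball, so $W^{[t]}\ge c(1+|y|)^{2-N}$. The left inequality in \eqref{BC}, with final time $T$, now gives the lower bound.

By interior parabolic regularity, the families $w^{[t]}$ and $W^{[t]}$ are bounded in $C^\infty_{\rm loc}((0,\frac34]\times\RR^N)$. Every snapshot near $T$ is a rescaling of some $W^{[\tilde t]}(\frac12,\cdot)$, with factors bounded above and below by \eqref{twosided}. So these snapshots are bounded in $C^\infty_{\rm loc}(\RR^N)$, and satisfy \eqref{twosided} with $\sigma=0$.

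\begin{lem}[The eccentricity decays]\label{Lem.round}
We have $\kappa(t)-1\le C(T-t)^\gamma$.
\end{lem}
\begin{proof}
Fix $t\ge t_1$. In this proof $a,\PP,g_j,h_{ij}$ refer to $W^{[t]}$, and constants do not depend on $t$. By \eqref{twosided} and $m\le\frac1{8N}$, we have $a\ge c(1+|y|)^{N+4}$.

\step{1}{For every $R'$ we have $h_{ij}\ge c(R')>0$ in $[\frac18,\frac12]\times\overline B_{R'}$.} By \eqref{ids}, $h=h_{ij}$ satisfies
\[
h_\sigma\ge a\Big(\Delta h+\frac2{y_i}\partial_ih+\frac2{y_j}\partial_jh\Big).
\]
If we regard $|y_i|$ and $|y_j|$ as the lengths of two vectors of $\RR^3$, the bracket is the Laplacian of $\RR^{N+4}$. So the strong maximum principle applies, also where $y_iy_j=0$.

If the claim failed, a smooth limit $W_\infty$ of functions $W^{[t]}$ would have $h\ge0$ vanishing at some point. Then $\partial_{ij}W_\infty\equiv0$ at earlier times. As $W_\infty$ and $\nabla W_\infty$ tend to zero at infinity, this gives $W_\infty\equiv0$ at those times. This contradicts $W_\infty(\sigma,0)\ge\frac14$.

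\step{2}{We have $h_{ij}\ge c(1+|y|)^{-N-3}$ for $\frac14\le\sigma\le\frac12$.} Consider
\[
\Psi=y_iy_j\Big(|y|^{-N-3}-(\tfrac14-\sigma)_+|y|^{-N-2}\Big).
\]
The function $y_iy_j|y|^{-N-2}$ is harmonic, and $\Delta(y_iy_j|y|^{-N-3})=(N+3)y_iy_j|y|^{-N-5}$. So $\PP\Psi\le0$ in $\Sigma\setminus B_{R'}$ if $R'\ge8$ is large. Also, $\Psi\le0$ in this set at $\sigma=\frac18$, and $\Psi\to0$ at infinity. By \eqref{ids}, $\partial_{ij}W^{[t]}$ is a nonnegative supersolution in $\Sigma$. Step 1 and the maximum principle give $\partial_{ij}W^{[t]}\ge c\Psi$ for $\frac18\le\sigma\le\frac12$, which proves the claim.

\step{3}{Conclusion.} For $i\neq j$ we have $\partial_ig_j=-y_ih_{ij}$. Therefore $g_j(y)\le g_j(y_je_j)\le C$ for $\frac14\le\sigma\le\frac12$. By Step 2, $2ah_{ij}\ge c_1g_j$ for these times, with $c_1>0$. By \eqref{ids},
\[
y_iy_j\Big[\big(1+(\kappa(t)-1)e^{-c_1(\sigma-1/4)}\big)g_j-g_i\Big]
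\]
is then a supersolution in $[\frac14,\frac12]\times\Sigma$. It is nonnegative at $\sigma=\frac14$ by Lemma \ref{Lem.ecc}, so it stays nonnegative. Hence $\kappa(t^+)-1\le e^{-c_1/4}(\kappa(t)-1)$. Since $T-t_k$ is at least a geometric sequence, the lemma follows.
\end{proof}

\subsection{Convergence to the anomalous profile}
\begin{prop}[Extinction of ellipsoidal solutions]\label{Prop.King}
There is an anomalous profile $F$ such that, with $\FF=\Gamma*F$ and $s=T-t$ small,
\begin{equation}\label{Wconv}
\big|W(t,x)-s^{\alpha+2b}\FF(x/s^b)\big|\le Cs^{\alpha+2b+\gamma}\chi(x/s^b).
\end{equation}
Moreover $A(t)\asymp s^\alpha$, $\ell(t)\asymp s^b$, $\alpha>0$, $0<b<\frac12$, and $\alpha\to0$ as $m\to0$. Finally,
\begin{equation}\label{tail}
\begin{gathered}
F^m\asymp\FF\asymp(1+|y|)^{2-N},\qquad|y\cdot\nabla F^m|\le CF^m,\\
F^m(y)/\Gamma(y)\to(\alpha+Nb)\|F\|_{L^1}\quad\text{as }|y|\to\infty .
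\end{gathered}
\end{equation}
\end{prop}
\begin{proof}
\step{1}{The snapshots converge.} Let $s_k=T-t_k$ with $k$ large, let $t,t'\ge t_k$, and put $f=W^{[t]}-W^{[t']}$. By \eqref{Hpinch} and Lemmas \ref{Lem.snap} and \ref{Lem.round}, both snapshots lie within $\eps$ of $Z_{I/N}$, and $|Jf(0)|\le Cs_k^\gamma$. Proposition \ref{Prop.step}(ii) gives
\[
\|S_\theta f\|_*\le Cs_k^\gamma+\tfrac1{100}\|f(0)\|,\qquad|JS_\theta f|\le Cs_k^\gamma+o(1)\|f(0)\| .
\]
Let $(k_1,\mu_1)$ and $(k_2,\mu_2)$ be the factors in \eqref{renorm} for $t$ and $t'$, with $\vartheta=\theta$. Then
\[
\NN_{t^+}-\NN_{t'^+}=k_1(S_\theta f)(\mu_1\,\cdot)+\frac{k_1}{k_2}\NN_{t'^+}\Big(\frac{\mu_1}{\mu_2}\,\cdot\Big)-\NN_{t'^+} .
\]
We have $|k_1-k_2|+|\mu_1-\mu_2|\le C|JS_\theta f|$. By Lemma \ref{Lem.snap}(iii), the norm of the right-hand side is at most $2\|S_\theta f\|_*+C|JS_\theta f|$, with $C$ independent of $m$. So, for $m$ small,
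\[
\|\NN_{t^+}-\NN_{t'^+}\|\le\tfrac12\|\NN_t-\NN_{t'}\|+Cs_k^\gamma .
\]
Every time in $[t_{k+1},T)$ has the form $t^+$ with $t\ge t_k$. Hence the diameters $\omega_k$ of the sets $\{\NN_t:t\ge t_k\}$ satisfy $\omega_{k+1}\le\frac12\omega_k+Cs_k^\gamma$. It follows that $\|\NN_t-\NN_\infty\|\le Cs^\gamma$ for some $\NN_\infty$. This limit is smooth, and it is radial because $\kappa(t)\to1$.

\step{2}{The scales are powers.} Interpolating with the bounds in $C^\infty_{\rm loc}$, we get
\[
-\Delta\big(w^{[t]}\big)^m(0,0)=\nu+O(s^\gamma)
\]
for a constant $\nu$. We have $\nu\ge0$, since $w$ is maximal at the origin. The equation and the dual equation at $x=0$ give
\[
\frac{d}{dt}\log A=-\frac{\nu+O(s^\gamma)}\tau,\qquad\frac d{dt}\log W(t,0)=-\frac1\tau .
\]
As $\tau=A^{-m}W(t,0)$, we get $\tau'=-1+m\nu+O(s^\gamma)$. Since $\tau\asymp s$, necessarily $m\nu<1$, and $\tau=(1-m\nu)s\,(1+O(s^\gamma))$. Put $\alpha=\nu/(1-m\nu)$ and $2b=1-(1-m)\alpha$. Integrating, we find constants $A_*,\ell_*>0$ with
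\[
A=A_*s^\alpha(1+O(s^\gamma)),\qquad\ell=\ell_*s^b(1+O(s^\gamma)).
\]
Now \eqref{Wconv} follows from Step 1 and Lemma \ref{Lem.snap}(iii), with $\FF=A_*\ell_*^2\NN_\infty(\cdot/\ell_*)$. By Lemma \ref{Lem.snap}(ii), $\alpha\to0$ as $m\to0$. In particular $b>0$.

\step{3}{The profile.} By \eqref{twosided}, $F=-\Delta\FF$ is positive and $F\le C(1+|y|)^{-4N}$. So $\FF=\Gamma*F$. The function $s^{\alpha+2b}\FF(x/s^b)$ is a locally smooth limit of rescalings \eqref{scaling} of $W$, and so it solves the dual equation. Hence \eqref{King} solves \eqref{FDE}, and
\[
F^m=(\alpha+2b)\FF-b\,y\cdot\nabla\FF .
\]
Since $\FF$ is the potential of a radial, rapidly decaying function, this identity gives \eqref{tail}. Thus $F$ is an anomalous profile. If $\alpha$ were zero, then $\Delta F^m=b\,y\cdot\nabla F$, and the strong maximum principle would make $F$ constant. So $\alpha>0$ and $b<\frac12$.
\end{proof}

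\section{Asymptotic behaviour for the Cauchy--Dirichlet problem}\label{Sec.asympt}
\subsection{Selection of an ellipsoidal solution}
Fix a positive definite matrix $H_0$ of trace one. Choose $\kappa_0$ that is admissible in Section \ref{Sec.ell} for all $H$ near $H_0$, and let $\lambda=1/(N\kappa_0)$. The next result is a local criterion, uniform with respect to the domain and the datum.

\begin{prop}[A criterion for self-similar extinction]\label{Prop.shadow}
There are $\eps_0,d_1,m_1>0$, depending only on $N,H_0,\beta$, with the following property. Let $m<m_1$, and let $u$ be a solution in $D\supset B_{d_1}$ with $\|U(0)-Z_{H_0}\|_*\le\eps_0$. Then its extinction time satisfies $T\le2$. Moreover, there are $x_*\in B_{r_0}$, an anomalous profile $F$ and $C,\gamma>0$ such that, for $s=T-t$ small,
\begin{equation}\label{Uconv}
\big|U(t,x)-s^{\alpha+2b}\FF(y)\big|\le Cs^{\alpha+2b+\gamma}\chi(y),\qquad y=\frac{x-x_*}{s^b},\quad x\in\RR^N .
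\end{equation}
\end{prop}
\begin{proof}
\step{1}{The family.} If $P$ is a small quadratic polynomial, there are unique $(A,\ell,x_P,H)$ near $(1,1,0,H_0)$, depending smoothly on $P$, such that
\[
Q_{H_0}+P=A\ell^2Q_H\Big(\frac{\cdot-x_P}\ell\Big).
\]
Let $w_P$ be the ellipsoidal solution with datum $A\mathbf 1_{x_P+\ell E_H}$. We use its times $t_k$ and its normalizations $[t]$, centred at $x_P$, and we set
\[
f_k=(U-W_P)^{[t_k]}(0,\cdot),\qquad p_k(P)=Jf_k .
\]
If $U(0)$ were equal to $Z_{H_0}$, we would have $p_0(P)=-P+O(|P|^2)$, and $\|f_0\|\to0$ as $P\to0$. So we can choose $0<r\le\theta\eps/(20C_1)$, and then $\eps_0$, such that $x_P\in B_{r_0}$ and
\begin{equation}\label{start}
|p_0(P)+P|<r/2,\qquad\|f_0\|\le\eps\qquad\text{for }|P|\le2r .
\end{equation}

\step{2}{Iteration.} We claim that, if $|p_j|\le2^{-j}r$ for all $j\le k$, then
\begin{equation}\label{iter}
\|f_j\|\le2^{-j}\eps\quad(j\le k+1),\qquad|p_{k+1}-\Lambda_\theta p_k|\le2^{-k-2}r .
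\end{equation}
We argue by induction, assuming $\|f_k\|\le2^{-k}\eps$. By Lemma \ref{Lem.snap}(i), both normalized potentials at time $t_k$ lie within $2\eps$ of $Z_{H(t_k)}$. By Lemma \ref{Lem.snap}(ii) and $\theta\le\frac1{32}$, the normalized domain contains the ball of radius $4^{k-1}d_1$. Proposition \ref{Prop.step}(ii) and \eqref{renorm} give
\[
\|f_{k+1}\|\le2C_1\theta^{-1}2^{-k}r+\tfrac1{50}2^{-k}\eps+4C_12^{-k}d_1^{-1/2}\le2^{-k-1}\eps
\]
if $d_1$ is large. They also give $|p_{k+1}-\Lambda_\theta p_k|\le o(1)(\|f_k\|+|\Lambda_\theta p_k|)$, which is at most $2^{-k-2}r$ for $m$ small. This proves \eqref{iter}.

Under the same hypothesis, $u$ has not vanished at time $t_{k+1}$. Since $w_P$ depends continuously on $P$, in $L^1$ and therefore locally smoothly, $p_{k+1}$ is continuous on the set where this hypothesis holds.

\step{3}{Degree argument.} Define the open sets
\[
\OO_k=\{P:\ |P|<2r,\ \ |p_j(P)|<2^{-j}r\ \text{ for all }j\le k\}.
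\]
We show by induction that $|p_k|=2^{-k}r$ on $\partial\OO_k$ and that $\deg(p_k,\OO_k,0)\ne0$. For $k=0$ this follows from \eqref{start}.

Assume it for $k$. On $\partial\OO_k$ we have $|\Lambda_\theta p_k|\ge2^{-k}r$. By \eqref{iter}, the segment joining $\Lambda_\theta p_k$ to $p_{k+1}$ stays outside the closed ball of radius $2^{-k-1}r$. Hence $\overline{\OO_{k+1}}\subset\OO_k$, and $|p_{k+1}|=2^{-k-1}r$ on $\partial\OO_{k+1}$. By excision and homotopy,
\[
\deg(p_{k+1},\OO_{k+1},0)=\deg(p_{k+1},\OO_k,0)=\deg(\Lambda_\theta p_k,\OO_k,0)\ne0 .
\]
So the compact sets $\overline{\OO_k}$ are nonempty and nested. Fix $P$ in their intersection, and let $x_*=x_P$.

\step{4}{Conclusion.} For this $P$ we have $\|f_k\|\le2^{-k}\eps$ for all $k$. The solution $u$ is positive at every $t_k$, and $U(t_k)\to0$. So $u$ and $w_P$ have the same extinction time $T$, and $T\le2$ by Lemma \ref{Lem.snap}(ii). By \eqref{wmax}, for $t\in[t_k,t_{k+1}]$,
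\[
|U-W_P|\le2^{-k}\eps\,A(t_k)\ell(t_k)^2\,\chi\Big(\frac{x-x_*}{\ell(t_k)}\Big).
\]
On this interval $s\asymp\tau(t_k)\ge c(\theta/2)^k$, so $2^{-k}\le Cs^\gamma$. Proposition \ref{Prop.King} now gives \eqref{Uconv}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{Thm.main}]
\step{1}{Entering the ellipsoidal regime.} Let $\beta$ be as in Section \ref{Sec.core} and smaller than the H\"older exponent of $u_0$ near $x_0$. Put
\[
A_0=u_0(x_0)=-\Delta U_0(x_0)>0,\qquad H_0=-D^2U_0(x_0)/A_0 .
\]
For a small $\ell_0>0$ let $L=U_0(x_0)/(A_0\ell_0^2)-1$ and
\[
\tilde U(t,y)=\frac{U\big(A_0^{1-m}\ell_0^2(t+L),\,x_0+\ell_0y\big)}{A_0\ell_0^2}.
\]
By Taylor's formula, $\tilde U(-L)=L+Q_{H_0}+O(\ell_0^\beta)$ in $C^{2,\beta}(B_R)$. Since the maximum of $U_0$ is unique and nondegenerate, $\tilde U(-L)\le L-2$ outside $B_R$ when $\ell_0$ is small. The rescaled domain contains a ball $B_{c/\ell_0}$ and has diameter at most $C\sqrt L$. Hence $\tilde U(-L)\le CL^{5/4}\chi\le\frac12L^2\chi$.

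So $\tilde U$ is $(C\ell_0^\beta,L)$-prepared at $H_0$. With $x_0,A_0,H_0,\ell_0,L$ kept fixed, this remains true for all data close to $u_0$. By Lemma \ref{Lem.one}(d), Proposition \ref{Prop.shadow} applies to $\tilde U$ at $t=0$, if we take first $\ell_0$ and then $m$ small.

In the original variables we obtain \eqref{Uconv} with a rescaled profile. We also obtain $|x_*-x_0|\le r_0\ell_0$ and $T=A_0^{-m}U_0(x_0)+O(\ell_0^2)$. As $\ell_0$ can be taken arbitrarily small when $m\to0$, this and Proposition \ref{Prop.King} prove \eqref{selection}.

\step{2}{From the potential to the density.} Now $m$ is fixed. Write $K=s^\alpha F(y)$ and $\KK=s^{\alpha+2b}\FF(y)$, with $y=(x-x_*)/s^b$. Then $\partial_s\KK=K^m$ and $\alpha+2b=1+m\alpha$. By \eqref{tail},
\begin{equation}\label{Ktime}
K^m\asymp\KK/s,\qquad|\partial_sK^m|\le CK^m/s .
\end{equation}
Insert \eqref{Uconv} in \eqref{BC}, with $t_0=0$ and $h=s^{1+\gamma/2}$. We get $|u^m-K^m|\le Cs^{m\alpha+\gamma/2}\chi(y)$ in $\RR^N$. In particular, both $u^m$ and $K^m$ are at most $Cs^{m\alpha}\chi(y)$. Since $m\le\frac1{8N}$,
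\begin{equation}\label{uconv}
|u-K|\le Cs^{\alpha+\gamma/2}(1+|y|)^{-4N},\qquad u\le Cs^\alpha(1+|y|)^{-4N}.
\end{equation}
Let $M=\int K\,dx=s^{\alpha+Nb}\|F\|_{L^1}$. It follows that
\[
\Gamma*u=\KK\,(1+O(s^{\gamma/2})),\qquad\int u\,dx=M(1+O(s^{\gamma/2})).
\]

\step{3}{The potential up to the boundary.} We claim that, for some $\gamma'>0$,
\begin{equation}\label{Urel}
U=\omega\,\KK\,(1+O(s^{\gamma'}))\qquad\text{uniformly in }\Omega .
\end{equation}
Let $\rho=s^{b/2}$, and recall that $\KK\asymp M(s^b+|x-x_*|)^{2-N}$.

Suppose first that $|x-x_*|\le\rho$. Then $|G(x,z)-\Gamma(x-z)|\le C$ for all $z\in\Omega$, so $U=\Gamma*u+O(M)$. Also $M\le C\rho^{N-2}\KK$ and $\omega=1+O(\rho^{N-2})$. This gives \eqref{Urel}.

Suppose now that $|x-x_*|\ge\rho$. The function $G(x,\cdot)$ is positive and harmonic in $B_\rho(x_*)$. Hence
\[
G(x,z)=G(x,x_*)\big(1+O(|z-x_*|/\rho)\big)\qquad\text{for }z\in B_{\rho/2}(x_*).
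\]
Outside this ball, \eqref{uconv} gives $u\le CMs^{Nb}$. Moreover $\int_\Omega G(x,z)\,dz\le C\dist(x,\partial\Omega)\le CG(x,x_*)$. Therefore
\[
U=MG(x,x_*)\big(1+O(s^{\gamma/2}+s^{b/2})\big).
\]
Since $F$ is radial and decays rapidly, $\KK=M\,\Gamma(x-x_*)(1+O(s^{b/2}))$ in this region. This completes the proof of \eqref{Urel}.

\step{4}{Conclusion.} The factor $\omega$ does not depend on time. Insert \eqref{Urel} in \eqref{BC}, with $h=s^{1+\gamma'/2}$, and use \eqref{Ktime}. We obtain $u^m=\omega K^m(1+O(s^{\gamma'/2}))$ uniformly in $\Omega$, which is \eqref{main.est}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.GHP}]
By Hopf's lemma, $\omega\asymp\dist(\cdot,\partial\Omega)$. The first and third assertions follow from \eqref{main.est} and \eqref{tail}. The second follows from \eqref{uconv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.generic}]
Openness follows from the Schauder estimates for $U_0$. For density, replace $u_0$ by $u_0+\eta$ with $\eta>0$ small, and let $x_0$ be a maximum point of the resulting potential. Choose $\varphi\in C_c^\infty(\Omega)$ with a unique, nondegenerate maximum at $x_0$. For small $\eta'>0$ the datum $u_0+\eta-\eta'\Delta\varphi$ is positive. Its potential is the previous one plus $\eta'\varphi$, so this datum is nondegenerate.

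If $\Omega$ is convex and $u_0$ is a positive constant, then $\sqrt{U_0}$ is concave \cite{Ke} and has negative definite Hessian \cite{KL}. So the maximum of $U_0$ is unique and nondegenerate.
\end{proof}

\end{document}
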